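\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\adv}{\operatorname{adv}}
\newcommand{\hit}{\operatorname{hit}}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\renewcommand{\paragraph}[1]{\vspace{.2cm}\noindent\textbf{#1}}
\newcommand{\question}[2]{\begin{center}\fbox{\parbox{0.9\textwidth}{\textbf{Question #1.} #2}}\end{center}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Optimal Bounds for Hashing Without Secrets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hash tables run in constant time as long as whoever chooses the keys cannot see inside the table. We determine what happens when they can. Against an adversary that reads its memory, every dictionary of near-linear size needs $\Omega(\log\log n)$ amortized probes per operation. This holds even if the dictionary flips fresh coins in every operation, errs with probability $1/3$, and keeps $n^{0.99}$ words hidden. The bound is tight, and it is part of a tight tradeoff: for insertion time $t_u$ between $\log\log n$ and $\log n/\log\log n$, the optimal query time is
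$\Theta\bigl(\log\bigl(2+\frac{\log n}{t_u\log\log n}\bigr)\bigr)$.
The lower bound comes from one attack that applies to every data structure in the cell-probe model. For tables with no hidden state and unamortized time bounds, the attack runs in polynomial time.
\end{abstract}

\section{Introduction}

The analysis of a hash table almost always assumes that the keys are independent of the table's random choices. Under this assumption even very restricted tables are now well understood. Farach-Colton, Krapivin and Kuszmaul gave tight bounds for open addressing when keys are never moved \cite{FKK24}, and obtained constant-time insertions and queries at every load factor when keys may be moved \cite{FKK26}.

The assumption amounts to a demand for secrecy. A user who learns how a table is laid out can choose keys that collide, and this is the basis of practical denial-of-service attacks \cite{CW03}. We ask whether some better design could do without secrecy, and we prove that none can.

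\paragraph{Background.}
A \defn{dictionary} supports insertions and membership queries on a set of at most $n$ keys from $[u]$. We work in the cell-probe model. The \defn{memory} has $S$ cells of $w$ bits, where $n\le S\le 2^w$ and $2n\le u\le 2^w$. The \defn{cost} of an operation is the number of probes (reads or writes) that it makes. The dictionary also has a \defn{secret} of $\sigma$ words, $1\le\sigma<n$, which it reads and writes for free. (A table with no secret ignores these words.) Operations may flip fresh coins and may consult a public random string, such as a fully random hash function. Nothing else persists between operations. The model includes chaining, all forms of open addressing with or without reordering, and any policy for rehashing.

A \defn{white-box adversary} chooses operations one at a time. It sees the public string, the answers, and the memory between operations. It does not see the secret and cannot predict future coins.

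We ask very little of the dictionary. Let $t_u,t_q\ge1$, and give each insertion a \defn{charge} of $t_u$ and each query a charge of $t_q$. Consider only adversaries whose total charge never exceeds $nt_u$. The dictionary has \defn{amortized times $(t_u,t_q)$} if its expected total cost against each of them is at most $nt_u$. This follows from the usual definitions of expected or amortized time. An adversary may declare one query, before it is executed, to be its \defn{challenge}. The dictionary has \defn{error at most $1/3$} if no adversary obtains a wrong answer to its challenge with probability greater than $1/3$.

By the \defn{standard regime} we mean $w=\Theta(\log n)$, $u=n^{1+\Theta(1)}$, $S\le n\polylog n$ and $\sigma\le n^{0.99}$. Logarithms are binary, and we write
$$\Delta=\log n/\log\log n.$$

One way to withstand a white-box adversary is to be deterministic. A recent preprint \cite{Det26} shows that deterministic linear-space dictionaries cannot run in constant time, which settles a long-standing problem \cite{Tho13}. So hash tables need randomness. It does not follow that they need secrets, since even a fully exposed table can flip coins that nobody can predict.

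\question{1}{Can a randomized dictionary of near-linear size run in constant expected time against an adversary that sees its memory?}

Fresh coins do help. A deterministic dictionary with constant-time queries needs polynomial time per insertion \cite{Det26}. In contrast, \"Ostlin and Pagh \cite{OP02} store each key at many of its neighbors in a fixed expander and let a query probe a random neighbor. They obtain constant expected query time with roughly logarithmic insertion time and space overhead, and they hide nothing.

\question{2}{What is the optimal tradeoff between insertion time and query time against such an adversary?}

\paragraph{This paper: Tight bounds for hashing without secrets.}
Our main result answers Question 1 in the negative.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that every dictionary with amortized times $(t_u,t_q)$ and error at most $1/3$ against white-box adversaries satisfies
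$$t_q\ \ge\ c\cdot\log\min\left\{\frac{\log(n/\sigma)}{\log w},\ \frac{\log(u/n)}{t_u\log(Sw/n)}\right\}.$$
In the standard regime, $t_q=\Omega(\log(2+\Delta/t_u))$, and hence $\max(t_u,t_q)=\Omega(\log\log n)$.
\end{theorem}

Thus queries take $\Omega(\log\log n)$ time even if insertions are allowed $\log^{0.99}n$ time. Hiding the seed of a hash function is not enough against an unbounded adversary: constant time requires $n/\polylog n$ secret words.

A matching upper bound answers Question 2. We call the data structure \defn{glass hashing}. It combines the table of \"Ostlin and Pagh with Willard's y-fast trie \cite{Wil83}, using each one to implement a part of the other.

\begin{theorem}\label{thm:upper}
In the standard regime there are dictionaries with no secret and no errors that have the following expected amortized costs against white-box adversaries.
\begin{enumerate}
\item Insertions and queries cost $O(\log\log n)$, in $O(n)$ space.
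\item For any $t_u\in[\log\log n,\Delta]$, insertions cost $O(t_u)$ and queries cost $O(\log(2+\Delta/t_u))$, in $O(nt_u)$ space.
\end{enumerate}
\end{theorem}

These dictionaries use a non-explicit expander, which a public random hash function supplies with high probability. We do not determine the tradeoff for $t_u=o(\log\log n)$.

Section \ref{sec:glass} proves Theorem \ref{thm:upper}. Section \ref{sec:attack} describes the adversary behind Theorem \ref{thm:lower}, which we call the \defn{rehearsal attack}, and Section \ref{sec:lower} analyzes it. Section \ref{sec:more} gives two consequences. First, against tables with no secret and unamortized time bounds, the attack runs in polynomial time, so cryptography does not help such tables. Second, even against an oblivious adversary, no constant-time linear-space hash table has failure probability $2^{-n^{1-o(1)}}$. This matches Kuszmaul's tables \cite{Kus22}, which achieve $2^{-n^{1-\gamma}}$ for every constant $\gamma>0$.

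\paragraph{Additional problem history and related work.}
Early lower bounds for deterministic dictionaries, by Dietzfelbinger et al.\ \cite{DKM94} and Sundar \cite{Sun91}, apply to restricted models of hashing. The closest work to ours is the cell-probe bound of \cite{Det26}. It leaves an exponential gap to the deterministic upper bound of $O((\log\log n)^2/\log\log\log n)$ \cite{AT07}. The deterministic case of Theorem \ref{thm:lower} narrows this to less than a quadratic gap. Our theorem does not imply the polynomial insertion bound of \cite{Det26}, which is false for randomized queries.

Lipton and Naughton \cite{LN93} studied adversaries that time a hash table, and Naor and Yogev \cite{NY15} studied adaptive attacks on Bloom filters. The term ``white-box adversary'' comes from streaming \cite{ABJ22}. A small secret alongside a large public memory is also the setting of memory checking \cite{NR09}.

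Our lower bound draws on several known ideas. Batches of geometrically decreasing size come from the chronogram method \cite{FS89}. Estimating a query's behavior from a random subset of the memory is a form of cell sampling \cite{KT00,PTW10}. Disposing of a probe by confining it to a few published cells comes from the predecessor lower bounds of P\v{a}tra\c{s}cu and Thorup \cite{PT06,PT07}. Finding likely probes by simulation is in the spirit of Impagliazzo and Rudich \cite{IR89}.

\section{Glass Hashing}\label{sec:glass}

In this section we prove Theorem \ref{thm:upper}. Memory is initially zero, and keys, values and addresses have $O(w)$ bits. All bounds hold against white-box adversaries. They are amortized in the usual sense, so work done during a query may be charged to earlier insertions.

\paragraph{A fast table in a large array.}
The first component is a version of the table of \"Ostlin and Pagh \cite{OP02}, which builds on \cite{BMRV02}. The idea of keeping records for some absent keys is theirs. The potential argument follows Brodal and Fagerberg \cite{BF99}.

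\begin{lemma}\label{lem:table}
Let $d$ be a positive multiple of $8$. Up to $N$ keys from $[V]$, with values, can be stored without errors at expected amortized cost $O(d)$ per insertion and $O(1)$ per lookup. The structure uses $O(N)$ words and an array of length $O(NdV^{16/d})$, of which $O(Nd)$ entries are ever written.
\end{lemma}

\begin{proof}
Divide the array into $d$ stripes of length $\lceil 2^{18}NV^{16/d}\rceil$. Let $\Gamma(x)$ consist of one random entry from each stripe. For a set $T$ of $k\le4N$ keys, reveal its $dk$ entries in order. Each repeats an earlier one with probability at most $2^{-16}V^{-16/d}$. The probability that some such $T$ has at least $dk/8$ repeats is therefore at most
$$\sum_{k\ge1}V^k\,2^{dk}\,(2^{-16}V^{-16/d})^{dk/8}\le 1/V.$$
Fix $\Gamma$ so that $|\Gamma(T)|\ge 7d|T|/8$ whenever $|T|\le4N$.

An entry is \emph{marked} if it lies in $\Gamma(x)$ for an inserted key $x$. A key is \emph{crowded} if more than half of its entries are marked. After $a\ge1$ distinct keys are inserted, fewer than $3a$ keys are crowded. Otherwise $3a$ of them would have at most $da+3da/2<\frac78d\cdot3a$ entries in total.

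Every inserted key has a \emph{record}, and so do some crowded keys, so there are at most $4a$ records. A record holds its key, its value or the flag ``absent'', and a count of the entries it \emph{owns}. Each entry holds its mark and a pointer to its owner. A new record for $x$ \emph{grabs} all of $\Gamma(x)$. Whenever a record is left with fewer than $d/2$ entries, it is placed on a stack and grabs its entries again before the operation ends. An insertion of $x$ scans and marks $\Gamma(x)$, and creates or updates the record of $x$.

Each grab costs $O(d)$. To count the grabs up to any moment, let $T$ be the keys that have records at that moment. By Hall's theorem there are disjoint sets $\Gamma^*(x)\subseteq\Gamma(x)$ of size $7d/8$, for $x\in T$. Call an entry \emph{misplaced} if it has an owner $x$ and lies outside $\Gamma^*(x)$. Any grab creates at most $d/8$ misplaced entries. A repeated grab by $x$ takes more than $d/2$ entries from other owners. At least $3d/8$ of these lie in $\Gamma^*(x)$ and stop being misplaced. Hence there are at most $|T|/2$ repeated grabs.

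A lookup of $x$ repeatedly probes a random entry of $\Gamma(x)$. If the entry is unmarked, $x$ is absent. If $x$ owns it, the record gives the answer. Otherwise the probe \emph{fails}, and with probability $1/d$ the lookup scans all of $\Gamma(x)$. The scan decides the lookup, and it creates an ``absent'' record if $x$ is crowded and has no record.

Apart from grabs, each probe has expected cost $O(1)$. If $x$ has a record or is not crowded, each probe succeeds with probability at least $1/2$. Every failed probe for any other key creates a record with probability $1/d$. The expected number of these probes is thus at most $d$ times the expected number of records, and we charge them to the insertions.
\end{proof}

\paragraph{Compressing the array.}
The second component is a y-fast trie whose hash table is given by Lemma \ref{lem:table}. We use dynamic fusion trees \cite{PT14}. These store $k$ keys with values deterministically in $O(k)$ words, at cost $O(1+\log k/\log w)$ per insertion or lookup.

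\begin{lemma}\label{lem:sparse}
An array of length $Nw^\ell\le 2^{O(w)}$ in which at most $N$ entries are ever written can be simulated without errors in $O(N)$ words, at expected amortized cost $O(\log(2+\ell))$ per access.
\end{lemma}

\begin{proof}
Cut the array into $N$ directly addressed segments, and view an offset within a segment as $\ell$ digits in base $w$. Each segment is divided by \emph{splitters} into intervals, and initially it has no splitters. The written entries of an interval are kept in a fusion tree, which is rebuilt in fresh memory whenever its size doubles. An interval with $2w^2$ written entries is split at its median. So the fusion trees take $O(N)$ words and $O(1)$ amortized time per access, and there is at most one splitter per $w^2$ written entries.

Each splitter points to the intervals on its two sides. For every prefix of a splitter we keep a \emph{node} of $O(w)$ words. For each possible next digit, the node stores the largest splitter below it with a smaller digit, or, if there is none, the smallest splitter below it. The nodes are indexed by segment and prefix in one table from Lemma \ref{lem:table}, with $d=\Theta(w)$. As $\ell=O(w)$, there are $O(N/w)$ nodes, and they and the table occupy $O(N)$ words. A new splitter affects $\ell+1$ nodes at total cost $O(w^2)$, which is $O(1)$ per written entry.

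To access an offset in a segment that has splitters, binary search for the longest prefix of the offset that has a node. This takes $O(\log(2+\ell))$ lookups. The node identifies a splitter equal or adjacent to the offset, and hence the correct interval.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
For the first part, apply Lemma \ref{lem:sparse} to the characteristic vector of the set, with $N=n$ and $\ell=O(\Delta)$.

For the second part, use Lemma \ref{lem:table} with $N=n$, $V=u$ and $d=8\lceil t_u/\log(2+\Delta/t_u)\rceil$. Store its array using Lemma \ref{lem:sparse}, with $O(nd)$ written entries and $\ell=O(1+\Delta/d)$. The space is $O(nd)$. An array access costs $O(\log(2+\Delta/d))=O(\log(2+\Delta/t_u))$. A query makes $O(1)$ accesses and an insertion makes $O(d)$, amortized and in expectation.
\end{proof}

\section{The Rehearsal Attack}\label{sec:attack}

Fix a dictionary as in Theorem \ref{thm:lower}. Suppose for contradiction that the minimum in the theorem is at least $2^{t_q/c}$, where $c$ is a sufficiently small constant.

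\paragraph{Flooding a table that can react.}
To flood a table with one hash function, we would insert keys that hash to a few cells. A general dictionary can respond by changing where its queries look. The adversary therefore needs cells that queries will still probe after the dictionary has responded.

Such cells exist once a large batch has been inserted and only smaller batches remain, since the dictionary can no longer afford to rewrite the large one. Each key $x$ then has a short list $L(x)$ of cells that a query for $x$ is likely to touch. The adversary finds these lists by rehearsing the rest of its attack on a copy of the table. It then narrows its supply of keys until all the lists fall in a set of cells that is too small to record the next batch. Narrowing uses up entropy in proportion to the length of the lists, which is where the factor $t_u$ in the theorem comes from.

A dictionary can binary search over such phases, so we cannot hope to gain one probe per phase. To defeat $t$ probes we use $2^{\Theta(t)}$ phases, arranged as the leaves of a binary tree.

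\paragraph{Parameters.}
Set
\begin{gather*}
t=\lceil 80000\,t_q\rceil,\qquad H=6t+10,\qquad D=2^H,\qquad q=200t^2,\qquad R=Dq,\\
\tau=\lceil10^6R^2t_u\rceil,\qquad \rho=10^4t\tau,\qquad \lambda=tq\rho,\qquad J=D^2\lambda,\qquad \varepsilon=1/(400J).
\end{gather*}
There will be $D$ phases, each with $q$ rounds of insertions, $\rho$ rehearsals, and lists of length at most $\lambda$. Let $G$ be the least power of two that is at least $(Jw)^{10}$, and let
$$K_0=G^{q+1},\qquad K_h=K_{h-1}^8\quad(1\le h\le H).$$
Our supposition gives $t_u\le w$. Hence $J=2^{O(t)}t_u$ and $\log K_H=2^{O(t)}\log w$. For small enough $c$ it follows that
\begin{equation}\label{eq:room}
n\ge4\sigma K_H\qquad\text{and}\qquad J\log(9K_HS/n)+1\le 0.01\log(u/n).
\end{equation}

In the hybrids below and throughout the analysis, queries are \defn{truncated}. A query that needs more than $t$ probes is stopped and rejects, and a shorter one is padded to $t$ probes with reads of cell $1$. Given the key, the coins and the secret, each probe is determined by the initial contents of the cells probed before it. We regard the public string as fixed and known.

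\paragraph{Rounds.}
The adversary maintains a distribution $\mu$ on $[u]$, initially uniform. A \defn{round} of size $k$ inserts $k$ independent samples from $\mu$, called its \defn{batch}. It then performs a \defn{drain}, which is a sequence of extra operations that uses up any credit the dictionary has saved. The \defn{budget} of the round is $\tau k$. The round \defn{changes} a cell if the cell's contents before and after the round differ.

The attack begins with one more drain. It \defn{aborts} if that drain has charge more than $nt_u/4$, or if the charge of some round or the number of cells it changes exceeds its budget.

\begin{lemma}\label{lem:drain}
Suppose an attack has $R$ rounds, with budgets summing to at most $n/4$, followed by a challenge. The drains can be chosen so that the total charge is at most $nt_u$, the attack aborts with probability at most $0.02$, and the probability of a challenge that needs more than $t$ probes is at most $0.01$.
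\end{lemma}

\begin{proof}
The adversary's \defn{view} consists of its operations and everything it has seen. A \emph{continuation} from a view is a strategy for further operations that keeps the total charge at most $nt_u$. Call a view \emph{$\gamma$-settled} if, conditioned on it, every continuation has expected cost at most $\gamma$ times its expected charge.

A $\gamma$-drain follows a continuation that maximizes $\E[\text{cost}-\gamma\cdot\text{charge}]$. One exists because there are finitely many deterministic continuations. The empty continuation is allowed, so the drain's expected cost is at least $\gamma$ times its expected charge. By maximality, it ends in a $\gamma$-settled view.

Let $\gamma_j=400(1+j/R)$. Start with a $\gamma_0$-drain, and end round $j$ with a $\gamma_j$-drain. The first drain has expected cost at most $nt_u$, and so expected charge at most $nt_u/400$. It causes an abort with probability at most $0.01$. As long as there is no abort, the charge so far plus that of the next batch is at most $nt_u/2$. So every batch fits within the limit, and so does the challenge, since $t_q\le n/2$ by (\ref{eq:room}).

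Let round $j$ have size $k$, and let $\alpha$ be the expected charge of its drain. The round starts in a $\gamma_{j-1}$-settled view, so
$$\gamma_j\alpha\le\E[\text{cost of the round}]\le\gamma_{j-1}(t_uk+\alpha).$$
Thus $\alpha\le2Rt_uk$. The round has expected charge at most $3Rt_uk$ and expected cost at most $2400Rt_uk$. By Markov's inequality it causes an abort with probability at most $0.01/R$. Finally, the challenge is made from an $800$-settled view, so its expected cost is at most $800t_q\le0.01t$.
\end{proof}

\paragraph{The algorithm.}
A \defn{label} is a function $g:[u]\to[S]$. To \defn{resample} along $g$ with $b$ draws, take independent samples $z_1,\dots,z_b$ from the distribution of $g(x)$, $x\sim\mu$, and replace $\mu$ by
$$\frac1b\sum_{i=1}^b\mu(\,\cdot\mid g=z_i).$$
The support of $\mu$ only shrinks, so from then on $g$ takes at most $b$ values on it.

The attack is built from \defn{blocks}, each with a height $h$ and a scale $s$. For $h\ge1$, write $K=K_{h-1}$. The block does the following.
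\begin{itemize}
\item Run its \emph{left child}, a block of height $h-1$ and scale $sK^6$.
\item For each label created so far in the attack, resample along it with $sK$ draws. Each such resampling is a \defn{step} of level $h$ and scale $s$.
\item Run its \emph{right child}, a block of height $h-1$ and scale $sK^4$.
\end{itemize}
A block of height $0$ is a \defn{phase}, and does the following.
\begin{enumerate}
\item Draw independent coin strings $r_1,\dots,r_\rho$ for the query algorithm.
\item For $a=1,\dots,q$, run a round of size $k_a=sG^{q+1-a}$. Let $X_a$ be its batch, and let $M_{a-1}$ be the memory just before it.
\item Let $L_0(x)=\emptyset$ for all $x$. For $i=1,\dots,\rho$, hold a rehearsal with the lists $L_{i-1}$, and use it to define $L_i$ as explained below.
\item Choose $i\in[\rho]$ uniformly at random, and set $L=L_{i-1}$.
\item Create $\lambda$ labels $g_1,\dots,g_\lambda$ such that $L(x)\subseteq\{g_1(x),\dots,g_\lambda(x)\}$ for all $x$, by listing $L(x)$ in order and padding with cell $1$.
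\end{enumerate}
The $i$-th \defn{rehearsal} takes place on a private copy of the dictionary. The copy has the current memory, and a secret drawn from its conditional distribution given the view. The adversary sets $L=L_{i-1}$ and simulates the attack from item 5 to the end of the last phase. This includes the rehearsals of later phases, so the definition is a finite recursion.

If the rehearsal does not abort, its $a$-th \defn{hybrid} is the following memory. Cells changed by some round after round $a$ of this phase have their final contents, and all other cells are as in $M_{a-1}$. Let $P_i^a(x)$ be the set of cells that a query for $x$ probes in this hybrid, using the coins $r_i$ and the rehearsal's final secret. If the rehearsal aborts, let $P_i^a(x)=\emptyset$. Define
$$L_i(x)=L_{i-1}(x)\cup P_i^1(x)\cup\dots\cup P_i^q(x),$$
and note that $|L_i(x)|\le tq\rho=\lambda$.

The whole attack consists of the initial drain and one block of height $H$ and scale $s_0=\lfloor n/(4K_H)\rfloor$. By (\ref{eq:room}), every scale is at least $s_0\ge\max\{\sigma,n/(8K_H)\}$. There are $D\lambda$ labels and at most $(D-1)D\lambda$ steps, so labels and steps together number at most $J$.

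\begin{lemma}\label{lem:budget}
For a block of height $h$ and scale $s$, the budgets of its rounds sum to at most $sK_h$, and the budgets of all later rounds sum to at most $s$.
\end{lemma}

\begin{proof}
The budgets in a phase sum to at most $2\tau sG^q\le sK_0$. By induction, those in a higher block sum to at most $sK^7+sK^5\le sK^8$. The second claim is trivial for the root. It passes to a right child because $s\le sK^4$, and to a left child because $s+sK^5\le sK^6$.
\end{proof}

In particular, all budgets sum to at most $n/4$, and Lemma \ref{lem:drain} applies. To finish, the adversary picks one of the $R$ rounds uniformly at random. A \defn{positive challenge} queries a random key from that round's batch. A \defn{negative challenge} queries a fresh sample from the distribution $\mu$ that the round used.

\section{A Lower Bound for All Dictionaries}\label{sec:lower}

We show that the dictionary cannot tell the two challenges apart. To do so, its queries would have to hit the lists in most phases (Section \ref{sec:must}), and they cannot (Section \ref{sec:cannot}).

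\subsection{Common Definitions}

\begin{itemize}
\item A \defn{run} records the view, the batches, the successive distributions $\mu$, the chosen lists and labels, and the final secret. It is \defn{complete} if it does not abort. A rehearsal, appended to the history before it, is also a run.
\item In a complete run, $P(x,r)$ is the set of cells probed by the truncated query for $x$ with coins $r$ in the final state. For a distribution $\nu$ on keys, $\acc(\nu)$ is the probability that this query accepts, over $x\sim\nu$ and $r$. We identify a batch with its empirical distribution.
\item The \defn{advantage} of a phase with distribution $\mu$ is
$\adv=\frac1q\sum_{a=1}^q\bigl(\acc(X_a)-\acc(\mu)\bigr)$.
\item Section \ref{sec:cannot} assigns to each phase of scale $s$ a set $C$ of at most $s$ \defn{pinned} cells, as a function of the complete run. The \defn{hit rate} of the phase is
$$\hit=\Pr_{x\sim\mu,\,r}\bigl[(P(x,r)\setminus C)\cap L(x)\ne\emptyset\bigr].$$
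\item In a run that aborts, $\adv=\hit=0$ for all phases.
\end{itemize}

\subsection{Queries Must Hit the Lists}\label{sec:must}

The next lemma holds for any rule that assigns the sets $C$.

\begin{lemma}\label{lem:must}
Every phase satisfies $\E[\adv]\le\E[\hit]+0.04$.
\end{lemma}

The idea is that a query accepts a key of batch $X_a$ only by reading a cell that round $a$ changed. If rehearsals kept missing the lists, each key of the batch would reach many different changed cells that other keys rarely reach. But the round changed only $\tau$ cells per key.

\begin{proof}
Fix $a\in[q]$. Write $k=k_a$ and $X=X_a$, and let $W$ be the set of cells changed by round $a$.

\emph{One rehearsal.} Suppose rehearsal $i$ is complete. Let $\acc_i$ and $\hit_i$ be its acceptance probability and hit rate with the coins fixed to $r_i$. Let $C_i$ be its pinned set for this phase, let $F_i$ be the set of cells changed after round $a$, and let $V_i=W\setminus F_i$.

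The final memory and the $a$-th hybrid agree outside $V_i$. So the two executions of a query either both probe $V_i$ or are identical. Let $\delta_{i,a}$ be the probability of the first case for $x\sim\mu$. The sets $V_i$ for different values of $a$ are disjoint, so
\begin{equation}\label{eq:chrono}
\sum_{a=1}^q\delta_{i,a}\le t.
\end{equation}

Let $Y_i$ be the set of keys $x$ with the following three properties: the hybrid execution rejects $x$; the set $P_i^a(x)$ avoids $C_i\cap V_i$; and the set $P_i^a(x)\setminus C_i$ avoids $P_1^a(x),\dots,P_{i-1}^a(x)$. Define $A_i(x)=P_i^a(x)\setminus(C_i\cup F_i)$ for $x\in Y_i$, and $A_i(x)=\emptyset$ otherwise.

A key lies in $Y_i$ if its two executions are identical, reject, and do not count toward $\hit_i$. Also, $A_i(x)\cap W\subseteq V_i$. Therefore
$$\mu(Y_i)\ge1-\acc_i(\mu)-\delta_{i,a}-\hit_i\qquad\text{and}\qquad\E_\mu|A_i(x)\cap W|\le t\delta_{i,a}.$$
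If $x\in Y_i$ is accepted in the final memory, then its two executions differ. So $P_i^a(x)$ contains a cell of $V_i$, and that cell is not in $C_i$. Therefore
$$\acc_i(X)\le1-X(Y_i)+\E_X|A_i(x)\cap W|.$$
Combining the three inequalities gives
\begin{equation}\label{eq:one}
\begin{split}
&\acc_i(X)-\acc_i(\mu)-\hit_i-(t+1)\delta_{i,a}\\
&\qquad\le\ \mu(Y_i)-X(Y_i)+\E_X|A_i(x)\cap W|-\E_\mu|A_i(x)\cap W|.
\end{split}
\end{equation}
If rehearsal $i$ aborts or is never held, take all of its sets to be empty and all of its numbers to be zero. Then (\ref{eq:chrono}) and (\ref{eq:one}) still hold.

\emph{Averaging over rehearsals.} Define
$$y(x)=\frac1\rho\sum_i\mathbf 1[x\in Y_i]\in[0,1],\qquad v(x)=\frac1\rho\sum_i\mathbf 1_{A_i(x)}\in\mathbb R^S.$$
The sets $A_1(x),\dots,A_\rho(x)$ are disjoint, by the third property of $Y_i$. Hence $\|v(x)\|_1\le t$ and $\|v(x)\|_2^2\le t/\rho$. If any rehearsal is held then $|W|\le\tau k$, so the average over $i$ of the right side of (\ref{eq:one}) is at most
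$$f_{y,v}(X)=\E_\mu y-\E_Xy+\max_{|W'|\le\tau k}\langle\mathbf 1_{W'},\ \E_Xv-\E_\mu v\rangle.$$

Condition on everything before round $a$, including $r_1,\dots,r_\rho$. The batch $X$ consists of $k$ independent samples from $\mu$. For a \emph{fixed} pair $(y,v)$ with the above bounds, Cauchy--Schwarz gives
$$\E f_{y,v}(X)\le\sqrt{\tau k}\cdot\sqrt{t/(\rho k)}=0.01.$$
Changing one sample changes $f_{y,v}$ by at most $(t+1)/k$. By McDiarmid's inequality,
$$\Pr[f_{y,v}(X)>0.02]\le\exp\bigl(-2\cdot10^{-4}k/(t+1)^2\bigr)\le e^{-k/J}.$$

The actual pair $(y,v)$ depends on $X$, but it has a short description. It is determined by giving, for each rehearsal, whether it is complete, its final secret, the set $F_i$ with its final contents, and the sets $C_i$ and $C_i\cap V_i$. By Lemma \ref{lem:budget},
$$|F_i|\le s+\tau(k_{a+1}+\dots+k_q)\le3\tau k/G,$$
and $\sigma,|C_i|\le s\le k/G$. So $20\tau k/G$ words per rehearsal suffice, and at most $2^{20\rho\tau wk/G}\le2^{k/J^2}$ pairs can arise. As $k\ge G$, with probability at least $0.99$ all of them satisfy $f_{y,v}(X)\le0.02$.

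The left side of (\ref{eq:one}) is never more than $1$, so its average over $i$ has expectation at most $0.03$. Now average over $a$, using (\ref{eq:chrono}) and $(t+1)t/q\le0.01$:
\begin{equation}\label{eq:regret}
\frac1\rho\sum_{i=1}^\rho\E\left[\frac1q\sum_{a=1}^q\bigl(\acc_i(X_a)-\acc_i(\mu)\bigr)-\hit_i\right]\le0.04.
\end{equation}

\emph{The real run.} The adversary's coins affect the dictionary only through the operations, which are part of the view. So the secret used in a rehearsal has the same conditional distribution as the real one. Given that item 4 chooses $i$, the real run is therefore distributed exactly as rehearsal $i$. Moreover, $r_i$ is independent of that rehearsal's run, since it is first used afterward. Hence the left side of (\ref{eq:regret}) equals $\E[\adv-\hit]$.
\end{proof}

\subsection{Queries Cannot Keep Hitting the Lists}\label{sec:cannot}

\begin{lemma}\label{lem:cannot}
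The pinned sets can be assigned so that the average of $\E[\hit]$ over the $D$ phases is at most $0.02$.
\end{lemma}

Fix a complete run. We replay its schedule of phases and steps, so $\mu$ varies as it did during the attack, but \emph{all queries are evaluated in the final state}. Each query gets a string that can only increase during the replay, and that strictly increases between phases. A hit forces the string into a set of size at most $0.01D$. If $\mu$ never changed, this would already prove the lemma. Most of the work is to show that resampling does not undo the progress.

\paragraph{Nets and strings.}
For $h\in[H]$, let $\Lambda_h=K_{h-1}^2$. A \defn{piece} of level $h$ is a map $x\mapsto T(g(x))$, where $g$ is an existing label and each $T(z)$ is a set of at most $\Lambda_h$ cells. Each level $h$ has a \defn{net} $N_h(x)$, which is a union of pieces, a \defn{frozen net} $N_h^*(x)$, and a bit $\beta_h$. Initially all nets are empty and all bits are $0$.

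Pad each query to $H$ probes with further reads of cell $1$. The \defn{string} of $(x,r)$ is defined by a walk that starts at the first probe and visits the levels $h=H,H-1,\dots,1$. At level $h$, let $e_h$ be the cell of the current probe.
\begin{itemize}
\item If $e_h\in N_h^*(x)$, write $3$ and advance to the next probe.
\item Otherwise, if $e_h\in N_h(x)$, write $2$ and do not advance.
\item Otherwise, write $\beta_h$ and advance. In this case $(x,r)$ is \defn{free} at level $h$.
\end{itemize}
Strings are ordered lexicographically, with level $H$ most significant. During the replay we make three kinds of changes.
\begin{itemize}
\item[(a)] At the end of a phase, for each of its new labels $g$, add the piece $x\mapsto\{g(x)\}$ to every net $N_h$.
\item[(b)] When the left child of a block of height $h$ has ended, \defn{switch}: set $N_h^*=N_h$ and $\beta_h=1$, and return all lower levels to their initial state.
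\item[(c)] Just before a step of level $h$, add one piece to each of $N_H,\dots,N_{h+1}$, in that order. These pieces use the label of the step, and they are chosen in Lemma \ref{lem:pieces}.
\end{itemize}
Each net always has at most $J$ pieces.

When the steps of a block of height $h$ and scale $s$ have ended, let $C_h$ be the union of $N_h^*(x)$ over the support of $\mu$. We say that $C_h$ is pinned throughout the right child. Every label in $N_h^*$ has just been resampled, so $|C_h|\le J\cdot sK\cdot K^2$, where $K=K_{h-1}$. Since $s+JsK^3\le sK^4$, induction from the root shows that the ancestors of any block of scale $s$ pin at most $s$ cells during that block. For a phase, these cells form its set $C$.

Call a string \defn{blocked} if fewer than $t$ of its symbols differ from $2$.

\begin{lemma}\label{lem:strings}
The following hold.
\begin{enumerate}
\item Adding pieces never decreases a string, and a switch strictly increases every string.
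\item At the end of a phase, if $x$ is in the support of $\mu$ and $P(x,r)\setminus C$ meets $L(x)$, then the string of $(x,r)$ is blocked.
\item At most $0.01D$ strings are blocked.
\end{enumerate}
\end{lemma}

\begin{proof}
When pieces are added, consider the highest level whose symbol changes. The walk examines the same cell there as before, so the symbol changes from $0$ or $1$ to $2$. A switch at level $h$ preserves the higher symbols, and changes the symbol at level $h$ from $0$ to $1$ or from $2$ to $3$.

For the second claim, a cell in $L(x)\setminus C$ lies in every $N_h(x)$ and in no $N_h^*(x)$. The walk cannot advance past a probe to that cell, and this is one of the first $t$ probes.

Finally, the number of blocked strings is
$$\sum_{i<t}\binom Hi3^i\le12^t\sum_i\binom Hi4^{-i}=12^t(5/8)^{6t+10}D\le0.01D.\qedhere$$
\end{proof}

\paragraph{Reading free probes from a sample.}
The final memory can encode all the draws of a step, so strings may depend on those draws. We will show that the averages we need can be estimated from a part of the memory that is too small to encode them.

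A \defn{sample} of level $h$ consists of independent random sets of cells $Z_{h+1},\dots,Z_H$. Each set contains each cell with probability $p=K_{h-1}^{-7}$, pairwise independently. Two words describe such a set: identify cells with elements of $\mathbb F_{2^w}$, and take the preimage of a fixed set of density $p$ under a random affine map. This is possible because $1/p$ is a power of two and is at most $n\le2^w$. The sample gives $(x,r)$ the \defn{weight}
$$\omega(x,r)=\prod_{\substack{h'>h\\ (x,r)\text{ free at }h'}}\frac{\mathbf 1[e_{h'}\in Z_{h'}]}{p},$$
which has expectation $1$.

Call the sample \defn{light} if, for every step of level at most $h$, its sets contain at most $s$ cells that are changed after that step, where $s$ is the scale of the step. By Lemma \ref{lem:budget}, at most $sK_{h-1}^6$ cells are changed after such a step. By Markov's inequality and a union bound, a sample fails to be light with probability at most $JH/K_{h-1}\le\varepsilon$.

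Now consider a step with label $g$, and let $\mu$ be the distribution just before it. Let $z$ be distributed as $g(x)$ for $x\sim\mu$. We write $\E[\,\cdot\mid z]$ for the average over $x\sim\mu(\cdot\mid g=z)$ and $r$. Draw $z$, and then draw two pairs $(x,r)$ and $(x',r')$ independently given $z$. Let $\chi_h$ be the probability that they \defn{collide} at level $h$, meaning that both are free at level $h$ and have the same cell $e_h$.

\begin{lemma}\label{lem:variance}
Suppose $\chi_{h'}\le3/\Lambda_{h'}$ for all $h'>h$. Let $f(x,r)$ take values in a Euclidean unit ball. Then, over $z$ and a random sample of level $h$,
$$\E\,\bigl\|\E[\omega f\mid z]-\E[f\mid z]\bigr\|^2\le4K_{h-1}^{-9}.$$
\end{lemma}

\begin{proof}
The left side is the expectation, over the two pairs, of
$$\operatorname{Cov}\bigl(\omega(x,r),\omega(x',r')\bigr)\cdot\langle f(x,r),f(x',r')\rangle.$$
If the pairs collide at exactly $m$ levels above $h$, the covariance is $p^{-m}-1$. If the highest of these levels is $h+d$, then $m\le d$. With $K=K_{h-1}$ we have $\Lambda_{h+d}=K^{2\cdot8^d}$, so the expectation is at most
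$$\sum_{d\ge1}\chi_{h+d}\,p^{-d}\le\sum_{d\ge1}3K^{7d-2\cdot8^d}\le4K^{-9}.\qedhere$$
\end{proof}

Given a sample of level $h$, let $y_z=\E[\omega\cdot\mathbf 1_{\{e_h\}}\mid z]\in\mathbb R^S$. Let $T(z)$ consist of the $\Lambda_h$ cells with the largest coordinates in $y_z$, with ties broken by address. We call $x\mapsto T(g(x))$ the piece \defn{generated} by the sample.

\begin{lemma}\label{lem:pieces}
The pieces in (c) can be generated by light samples in such a way that afterward $\chi_h\le3/\Lambda_h$ for every level $h$ above the level of the step.
\end{lemma}

\begin{proof}
We go down from level $H$. A piece of level $h$ does not affect the higher levels, so we may assume the hypothesis of Lemma \ref{lem:variance}. Let $\bar y_z$ be the distribution of $e_h$ given $z$. By that lemma and Markov's inequality, some light sample has $\E_z\|y_z-\bar y_z\|^2\le8K_{h-1}^{-9}$. Use the first such sample in a fixed order.

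Deleting the $\Lambda_h$ largest coordinates of the probability vector $\bar y_z$ leaves a vector of norm at most $\Lambda_h^{-1/2}$. By the choice of $T(z)$, the part of $y_z$ outside $T(z)$ then has norm at most $\Lambda_h^{-1/2}+\|y_z-\bar y_z\|$. So the part of $\bar y_z$ outside $T(z)$ has norm at most $\Lambda_h^{-1/2}+2\|y_z-\bar y_z\|$. Once the piece is added, a pair that is free at level $h$ has $e_h\notin T(z)$. Hence
$$\chi_h\le\E_z\sum_{e\notin T(z)}\bar y_z(e)^2\le2/\Lambda_h+64K_{h-1}^{-9}\le3/\Lambda_h.\qedhere$$
\end{proof}

This completes the definition of the nets and pinned sets as functions of the run.

\paragraph{Resampling preserves progress.}
Let $\Psi(x,r)\in[0,0.01]$ be the number of blocked strings strictly smaller than the string of $(x,r)$, divided by $D$. The \defn{potential} at any point of the replay is $\psi=\E_{x\sim\mu,r}\Psi(x,r)$.

\begin{lemma}\label{lem:step}
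For each step, the probability that the run is complete and the step decreases $\psi$ by more than $3\varepsilon$ is at most $\varepsilon$.
\end{lemma}

\begin{proof}
Let the step have level $h$, scale $s$ and draws $z_1,\dots,z_b$. Consider the nets after (c), and let $\bar\Psi(z)=\E[\Psi\mid z]$. The step changes $\psi$ from $\E_z\bar\Psi(z)$ to $\frac1b\sum_i\bar\Psi(z_i)$. For a further sample $Z$ of level $h$, define
$$\Phi_Z(z)=\min\{1,\E[\omega\Psi\mid z]\}.$$

\emph{Claim.} The history before the step determines a family of at most $2^{J^2sw}$ functions into $[0,1]$ that contains $\Phi_Z$ for every complete run extending this history and every light $Z$.

To prove the claim, collect $Z$ and the samples that generated the pieces now in the nets. There are at most $JH+1$ of these samples. The nets below level $h$ are empty, so all of the samples have level at least $h$. Let $I$ be the set of cells that lie in one of these samples or are now pinned by a level above $h$. Let $\widetilde M$ be any memory that agrees with the final memory on $I$. Recompute the current pieces, in their order of creation, using $\widetilde M$, the final secret, and the same samples. We show by induction that they do not change.

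Consider a generated piece of level $h'$. It was created within the current block of height $h'$. So the pieces that were then above level $h'$ are still in the nets, and the frozen nets and pinned sets of those levels are the same as they are now. Follow the walk of a pair $(x,r)$ from level $H$ down to level $h'$, with $x$ in the support at that time. The walk needs the contents of a cell only when it advances. If it writes $3$, the cell is pinned. If it is free, then either the cell is in the sample or the weight of the pair is $0$. So $\widetilde M$ gives the same weight as the final memory, and it gives the same $e_{h'}$ whenever the weight is nonzero. The piece is therefore unchanged.

The same argument shows that $\omega\Psi$ is unchanged. Indeed, the symbol at level $h$ depends only on $x$ and the address $e_h$, and all lower symbols are $0$.

Now take $\widetilde M$ to be the memory at the time of the step, overwritten with the final contents on $I$. Because the samples are light, this alters at most $(JH+2)s$ cells. The samples, the altered cells with their contents, and the secret together fit in $J^2s$ words. All labels and distributions used in the recomputation belong to the history. This proves the claim.

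Given the history, the $b\ge sG$ draws are independent. By Hoeffding's inequality, except with probability $2^{J^2sw}e^{-2b\varepsilon^2}\le\varepsilon$, every function $\Phi$ in the family satisfies $\frac1b\sum_i\Phi(z_i)\ge\E_z\Phi(z)-\varepsilon$. Suppose this holds and the run is complete. Then
$$\frac1b\sum_i\bar\Psi(z_i)\ \ge\ \E_Z\,\frac1b\sum_i\Phi_Z(z_i)\ \ge\ \E_Z\E_z\Phi_Z(z)-2\varepsilon\ \ge\ \E_z\bar\Psi(z)-3\varepsilon.$$
The first inequality holds because $\E_Z\omega=1$. The second holds because $Z$ is light with probability at least $1-\varepsilon$. The third holds because Lemmas \ref{lem:variance} and \ref{lem:pieces} give $\E|\Phi_Z(z)-\bar\Psi(z)|\le2K_{h-1}^{-9/2}\le\varepsilon$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cannot}]
Consider a complete run in which no step decreases $\psi$ by more than $3\varepsilon$. The potential starts at $0$. By Lemma \ref{lem:strings}, adding pieces does not decrease it, and the switch that follows a phase increases it by at least that phase's $\hit/D$. Every phase but the last is followed by a switch. At the end of the last phase, the same lemma gives $\psi+\hit/D\le0.01$. So the average hit rate in this run is at most $0.01+3J\varepsilon$.

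By Lemma \ref{lem:step}, the other complete runs have total probability at most $J\varepsilon$. The expected average hit rate is therefore at most $0.01+4J\varepsilon=0.02$.
\end{proof}

\subsection{Completing the Proof}

It remains to check that resampling does not exhaust the universe. This is where we use the bound on space.

\begin{lemma}\label{lem:entropy}
The probability that the negative challenge queries an inserted key is at most $0.01$.
\end{lemma}

\begin{proof}
Let $\eta(\mu)=\sum_x\mu(x)\log(u\mu(x))\ge0$ be $\log u$ minus the entropy of $\mu$. Consider a step with label $g$ and $b$ draws. Let $\pi$ be the distribution of $g(x)$, and let $\hat\pi$ be the empirical distribution of the draws. The new distribution is $\mu'(x)=\mu(x)\hat\pi(g(x))/\pi(g(x))$, and $\E\mu'=\mu$. By Jensen's inequality,
$$\E\,\eta(\mu')-\eta(\mu)=\E\sum_z\hat\pi(z)\log\frac{\hat\pi(z)}{\pi(z)}\le\log\E\sum_z\frac{\hat\pi(z)^2}{\pi(z)}\le\log(1+S/b).$$
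There are at most $J$ steps, each with $b\ge n/(8K_H)$. So the distribution of any given phase satisfies $\E\,\eta(\mu)\le J\log(9K_HS/n)$, where we leave $\mu$ unchanged after an abort.

For any set $A$ of at most $n$ keys, the entropy of $\mu$ is at most $1+\mu(A)\log n+(1-\mu(A))\log u$. Thus $\mu(A)\le(\eta(\mu)+1)/\log(u/n)$. Take $A$ to be the set of inserted keys and apply (\ref{eq:room}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $p_+$ be the probability that the run is complete and the truncated positive challenge accepts. Define $p_-$ in the same way for the negative challenge. Then $p_+-p_-$ is the average of $\E[\adv]$ over the phases. By Lemmas \ref{lem:must} and \ref{lem:cannot},
$$p_+-p_-\le0.06.$$
On the other hand, the dictionary has error at most $1/3$. Lemma \ref{lem:drain} gives $p_+\ge1-0.02-0.01-1/3$, and Lemma \ref{lem:entropy} gives $p_-\le1/3+0.01$. So $p_+-p_->0.29$, a contradiction.

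In the standard regime the minimum in the theorem is $\Omega(\Delta/t_u)$. Together with $t_q\ge1$, this gives the last sentence of the theorem.
\end{proof}

\section{Lower Bounds Against Weaker Adversaries}\label{sec:more}

\subsection{Polynomial-Time Adversaries}

A short secret can serve as the key of a pseudorandom function, so Theorem \ref{thm:lower} should not be expected to hold in full for efficient adversaries. Without a secret, the attack is efficient.

\begin{corollary}
In the standard regime, consider a dictionary with no secret whose operations run in $\poly(n)$ time on any memory. Suppose that, against every polynomial-time white-box adversary, each insertion has expected cost at most $t_u$, each query has expected cost at most $t_q$, and the error is at most $1/3$. Then $t_q=\Omega(\log(2+\Delta/t_u))$.
\end{corollary}

\begin{proof}
Omit the drains. The conclusions of Lemma \ref{lem:drain} then follow directly from Markov's inequality, and the rest of the proof is unchanged. Nets, samples and pinned sets appear only in the analysis, and a rehearsal just runs the dictionary's code on a copy of the memory.

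Each phase starts $\rho+1$ continuations, so at most $D(\rho+1)^D\le K_H\le n$ phases are executed or simulated. Each phase, with the steps that follow it, takes $\poly(n)$ dictionary operations and arithmetic operations, since $u=\poly(n)$. A step increases the relative error in the stored values of $\mu$ by at most a constant factor, and a run has at most $J\le\log u$ steps. So $O(\log n)$ bits of floating-point precision change the distribution of the attack by at most $0.01$ in total variation, which preserves the contradiction.
\end{proof}

\subsection{Oblivious Adversaries}

An adversary that sees nothing can still guess the attack. This limits the failure probability of ordinary hash tables.

\begin{corollary}
Let $T$ be a constant. In the standard regime, consider a linear-space dictionary with free access to any number of hidden random bits. Suppose that on each fixed sequence of at most $n$ operations, with probability at least $1-p$, all answers are correct and all operations cost at most $T$. Then there is a constant $\gamma>0$ such that $p\ge2^{-n^{1-\gamma}}$ for all large $n$.
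\end{corollary}

\begin{proof}
Let $n'=\lfloor n^{1-2\gamma}\rfloor$. For large $n$ there are $(2u)^{n'}<2^{n^{1-\gamma}}$ sequences of $n'$ operations. If $p<2^{-n^{1-\gamma}}$, then some setting of the random bits succeeds on all of them. Fix this setting, and keep an operation counter in one word of secret. The result is a deterministic dictionary of capacity $n'$ with amortized times $(T,T)$. Since $\log(Sw/n')=(2\gamma+o(1))\log n$, Theorem \ref{thm:lower} gives $2^{T/c}=\Omega(1/(\gamma T))$. This is false when $\gamma$ is small enough.
\end{proof}

\end{document}
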